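\documentclass{article}

\usepackage{amsmath,amssymb}

\newcommand{\demph}[1]{\textbf{#1}}
\newcommand{\done}{\hfill\ensuremath{\Box}}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Wi}{\mathcal{W}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\El}{\mathrm{El}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newenvironment{proof}{\begin{trivlist}\item\textbf{Proof}\ }{\end{trivlist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{preexamples}[thm]{Examples}
\newenvironment{examples}{\begin{preexamples}\upshape}{\end{preexamples}}

\title{Signed Matrices as Graphs:\\
the Generalized Spectral Conjecture over Group Rings}
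\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A matrix with negative entries may have eigenvalues that look just like those
of a strongly connected aperiodic graph. We show that the negative entries can
then be removed by a strong shift equivalence. This proves the Generalized
Spectral Conjecture of Boyle and Handelman over every subring of the reals,
together with its analogue for graphs labelled by an arbitrary finite group.
\end{abstract}

\paragraph*{}

Imagine a directed graph on three vertices, with two loops at the first, one
edge from the second to the third, and minus one edge from the third to the
second. Its adjacency matrix is the first of
\[
A=\begin{pmatrix}2&0&0\\0&0&1\\0&-1&0\end{pmatrix},
\qquad
A'=\begin{pmatrix}1&1&0\\0&1&1\\2&0&0\end{pmatrix},
\]
so it has $2^n+i^n+(-i)^n$ closed walks of length $n$. Nothing in these numbers
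betrays the negative edge: the genuine graph with matrix $A'$ gives the same
ones. The imitation is imperfect, though. Modulo $5$, the eigenvalue $2$ has a
plane of eigenvectors for $A$ and only a line for $A'$. A perfect imitation
would be a graph whose matrix can be reached from $A$ by moves $UV\mapsto VU$,
where $U$ and $V$ are rectangular integer matrices. Is there one?

There is, and for a general reason. Call a non-negative matrix \emph{primitive}
if one of its powers is strictly positive. Informally, we prove the following.
\begin{quote}\itshape
Let $A$ be a square matrix over a subring $S$ of $\reals$. If the non-zero
eigenvalues of $A$ pass the evident tests for being those of a primitive matrix
over $S$, then moves $UV\mapsto VU$ over $S$ turn $A$ into a primitive matrix.
\end{quote}
The tests are that one eigenvalue should dominate the others and that the
traces of the powers should be possible counts of closed walks. The precise
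statement (Theorem~\ref{thm:main}) allows $S$ to be replaced by the group ring
$SG$ of any finite group. Primitive matrices over $\integers G$ are the
presentations of mixing shifts of finite type with a free $G$-action.

The question comes from Boyle and Handelman. Their Spectral
Conjecture~\cite{BH91} says that the tests characterize the non-zero spectra of
primitive matrices over $S$. They proved it in many cases, including
$S=\reals$, and Kim, Ormes and Roush~\cite{KOR} proved it for $S=\integers$.
The Generalized Spectral Conjecture asks for the whole equivalence class of $A$
to be realized. Its weak form, for shift equivalence, was posed in~\cite{BH93}
and verified there in special cases, such as that of integer matrices with
integer eigenvalues. The statement displayed above is the strong form. Boyle
and Schmieding~\cite{BS16} showed that the two forms are equivalent, and
in~\cite{BS17} they posed the corresponding realization problems over
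$\integers G$. See \cite[Section~6]{Boyle} for a survey. We know of no earlier
proof of the generalized conjecture for any $S$, even $\integers$ or $\reals$.
Our argument does not use the theorems of~\cite{BH91} and~\cite{KOR}, and
recovers the two characterizations just mentioned.

The method is suggested by work of Fiore and Leinster~\cite{FL} on bijections
between sets of trees. They pass from complex numbers to rings, and from rings
to rigs (rings without negatives). The second passage succeeds because a
solution of a suitable fixed-point equation is \emph{high}: every element is a
summand of it, so in its presence one may subtract. Our high elements are power
series, and our fixed-point equation is $y=1+ry$.

We first restate the moves in terms of the polynomial matrix $I-tA$
(Section~\ref{sec:rings}) and show that it is enough to make a certain matrix
of power series non-negative (Section~\ref{sec:rigs}). Next we prove that, with
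subtraction allowed, $I-tA$ can be brought arbitrarily close to any convergent
matrix with the same spectral data (Section~\ref{sec:approx}). We then build
such a matrix out of high series, which absorb the error of approximation
whatever its sign (Section~\ref{sec:high}). The theorem and some consequences
are in Section~\ref{sec:main}.

\paragraph*{Sources}
Besides highness, we borrow from~\cite{KOR} the plan of splitting $\det(I-tA)$
into factors $1-f$ with $f$ non-negative and then truncating;
Proposition~\ref{propn:truncate} is a matrix version of such a truncation. The
use of elementary operations on polynomial matrices
follows~\cite{BW,BS19}. Rings of convergent integer series, and the rounding of
coefficients, are familiar from Harbater~\cite{Harbater}.
Lemma~\ref{lemma:formal} is a form of the standard fact that, in the absence of
torsion, a Witt vector is determined by its ghost components.

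\section{Rings}
\label{sec:rings}

Throughout, $S$ is a subring of $\reals$ containing $1$, so $S$ is either
$\integers$ or dense. Also, $G$ is a finite group and $R=SG$. For the
conjecture of Boyle and Handelman, take $G$ to be trivial.

For $a=\sum a_g g\in\reals G$, put $\bar a=\sum a_g$ and $|a|=\sum|a_g|$. The
idempotent $e=|G|^{-1}\sum g$ satisfies $ae=ea=\bar a e$. For a matrix $X$ over
$\reals G$, put $|X|=\max_i\sum_j|X_{ij}|$, and let $\bar X$ and $X^{\reg}$ be
the real matrices obtained by applying the trivial and the regular
representation to each entry.

Let $\Cl$ be the set of conjugacy classes of $G$. For $c\in\Cl$, fix $g_c\in c$
and write $c^m$ for the class of $g_c^m$. Let $\tr\colon\reals G\to\reals\Cl$
be the linear map sending each group element to its class, and extend it to
square matrices by summing over the diagonal. Then $\tr(XY)=\tr(YX)$. The
coefficient of $c$ in $\tr X$ is written $\tr_c X$, and $|\tr X|$ means
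$\sum_c|\tr_c X|$.

For a ring $\Lambda$, let $\El_k(\Lambda)$ be the group generated by the
$k\times k$ elementary matrices $I+aE_{ij}$ ($a\in\Lambda$, $i\neq j$). For
square matrices $P$ and $Q$ over $R[t]$, write $P\sim Q$ if, after identity
blocks have been adjoined to give them a common size $k$, we have $Q=UPV$ for
some $U,V\in\El_k(R[t])$.

\begin{defn}\label{defn:sse}
Square matrices $A$ and $B$ over $R$ are \demph{strong shift equivalent over
$R$} if either, and hence both, of the following is true:
\begin{enumerate}
\item $B$ is obtained from $A$ by finitely many moves $UV\mapsto VU$, with $U$
and $V$ rectangular matrices over $R$
\item $I-tA\sim I-tB$.
\end{enumerate}
\end{defn}

(That (a) and (b) are equivalent, over any ring with identity, is a theorem of
Boyle and Schmieding~\cite{BS19}.)

We use two standard facts. First, if $X$ is invertible then elementary row and
column operations carry
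\[
\begin{pmatrix}X&Y\\Z&T\end{pmatrix}
\quad\text{to}\quad
X\oplus(T-ZX^{-1}Y).
\]
We call this \demph{eliminating} $X$. The order of the blocks is immaterial.
Second, by Whitehead's lemma, $\El_2(\Lambda)$ contains $\diag(u,u^{-1})$ and
$\diag(uvu^{-1}v^{-1},1)$ for all units $u$ and $v$.

Since $R$ need not be commutative, we need a substitute for the determinant.
For an invertible matrix $X$ over $\reals G[[t]]$, define
$\ell(X)\in t\,\reals\Cl[[t]]$ by
\[
\frac{d}{dt}\ell(X)=-\tr\Bigl(\frac{dX}{dt}X^{-1}\Bigr).
\]
Then $\ell$ takes both products and direct sums to sums, and vanishes on
elementary matrices. If $Y(0)=0$ then
\begin{equation}\label{eq:log}
\ell(I-Y)=\sum_{m\geq1}\frac{\tr(Y^m)}{m}.
\end{equation}
So when $X(0)=I$, applying the trivial and regular characters to $\ell(X)$
gives $-\log\det\bar X$ and $-\log\det X^{\reg}$.

To first order, every matrix of trace zero comes from $\El_k$. To make this
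explicit, let $k\geq2$ and let $b$ range over the matrices
\[
gE_{ij}\quad(i\neq j),
\qquad\qquad
gE_{ii}-g_cE_{11}\quad(g\in c,\ (g,i)\neq(g_c,1)).
\]
Any $k\times k$ matrix $Y$ over $\reals G$ can be written
\begin{equation}\label{eq:basis}
Y=\sum_b y_b\, b+\sum_c(\tr_cY)\,g_cE_{11},
\end{equation}
where each $y_b$ is a coefficient of an entry of $Y$. For $y\in tS[[t]]$,
define $U_b(y)$ in the two cases to be
\[
I+ygE_{ij},
\qquad\qquad
(I+ygE_{ii})(I+yg_cE_{11})^{-1}.
\]
Then $U_b(y)=I+yb+O(y^2)$. The units $1+yg$ and $1+yg_c$ are conjugate, so
$U_b(y)\in\El_k(R[[t]])$ by Whitehead's lemma.

\begin{lemma}\label{lemma:formal}
Let $X$ be a $k\times k$ matrix over $R[[t]]$, where $k\geq2$. Suppose that
$X(0)=I$ and $\ell(X)\equiv0\bmod t^n$. Then $UX\equiv I\bmod t^n$ for some
$U\in\El_k(R[t])$, and the coefficient of $t^n$ in $\ell(X)$ lies in $S\Cl$.
\end{lemma}
\begin{proof}
If $X\equiv I+t^mY\bmod t^{m+1}$ then $\ell(X)\equiv-t^m\tr Y\bmod t^{m+1}$.
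When $m<n$ this forces $Y=\sum y_bb$ with $y_b\in S$, and multiplying $X$ on
the left by $\prod_bU_b(-y_bt^m)$ makes it congruent to $I$ modulo $t^{m+1}$
without changing $\ell(X)$. Do this for $m=1,\ldots,n-1$, then truncate the
entries of the elementary factors used. This gives $U$, and the first sentence
of the proof, with $m=n$, gives the other claim.
\done
\end{proof}

\section{Rigs}
\label{sec:rigs}

The elements of $R$ with non-negative coefficients form a rig $R_+$. All
inequalities between elements, series or matrices are meant coefficientwise. An
element of $R_+$ is \demph{full} if all $|G|$ of its coefficients are positive.
A square matrix is \demph{primitive} if its entries lie in $R_+$ and some
positive power of it has every entry full. The two tests are as follows.

\begin{defn}\label{defn:perron}
A square matrix $A$ over $R$ satisfies the \demph{Perron condition}, with value
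$\lambda>0$, if either, and hence both, of the following is true:
\begin{enumerate}
\item $\lambda$ is an eigenvalue of $\bar A$, is a simple root of the
characteristic polynomial of $A^{\reg}$, and exceeds the modulus of every other
root
\item $A^n=\lambda^n e\,vw+O(\mu^n)$ for some $\mu$ with $0<\mu<\lambda$ and
some real column $v$ and row $w$ with $wv=1$.
\end{enumerate}
\end{defn}

(The idempotent $e$ splits $A^{\reg}$ into $\bar A$ and a second summand. Both
statements say that $\lambda$ is a simple, strictly dominant eigenvalue of the
first summand and exceeds the spectral radius of the second.)

\begin{defn}\label{defn:trace}
A square matrix $A$ over $R$ satisfies the \demph{trace condition} if
\begin{itemize}
\item $S=\integers$, and the numbers $o(n,c)$ defined recursively by
\[
\tr(A^n)=\sum_{d\mid n}\sum_{c\in\Cl}d\,o(d,c)\,c^{n/d}
\qquad(n\geq1)
\]
are all non-negative; or
\item $S$ is dense, and for all $m,n\geq1$ and $c\in\Cl$,
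\[
\tr_c(A^n)\geq0,
\qquad
\tr_c(A^n)>0\ \Rightarrow\ \tr_{c^m}(A^{mn})>0.
\]
\end{itemize}
\end{defn}

For trivial $G$ these are the conditions of~\cite{BH91}, the numbers
$n\,o(n,c)$ being the `net traces'.

\begin{propn}\label{propn:necessary}
Both conditions depend only on the sequence $(\tr(A^n))_{n\geq1}$. Both hold if
$A$ is strong shift equivalent over $R$ to a primitive matrix.
\end{propn}
\begin{proof}
The sequence determines the non-zero eigenvalues of $\bar A$ and $A^{\reg}$,
with multiplicities, which proves the first claim. It is unchanged by moves
$UV\mapsto VU$, so for the second we may take $A$ to be primitive. Then
$\bar A$ and $A^{\reg}$ are primitive real matrices, with the same spectral
radius since $|A^n|=|\bar A^n|$. The Perron--Frobenius theorem gives the Perron
condition.

Now view $A$ as a graph with edges labelled in $G$ (and positively weighted, if
$S$ is dense). If $S=\integers$ then $o(n,c)$ counts, up to rotation, the
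closed walks of length $n$ that are not repetitions of shorter ones and whose
labels have product in $c$. If $S$ is dense, the condition holds because a
closed walk can be repeated.
\done
\end{proof}

From now on, $\kappa$ denotes an element of $S$ with $0<\kappa\leq1$; thus
$\kappa=1$ if $S=\integers$. It will set the precision to which we choose
coefficients.

The trace condition enters the proof only through the next lemma. It says that
to any finite order, $A$ looks like a disjoint union of cycles.

\begin{lemma}\label{lemma:cycles}
Let $A$ satisfy the trace condition and let $N\geq1$. There is a finite family
of monomials $m_j=a_jg_jt^{n_j}$, with $g_j\in G$, $1\leq n_j\leq N$,
$a_j\in S$ and $0<a_j\leq\kappa^{n_j}$, such that
\[
\ell(I-tA)\equiv\sum_j\ell(1-m_j)\mod t^{N+1}.
\]
Moreover, $\sum_{j:\,n_j=d}a_j\leq|\tr(A^d)|$ for each $d$.
\end{lemma}
\begin{proof}
The last claim follows from the congruence, since every term on its right-hand
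side is non-negative. Suppose that monomials of degree less than $n$ have been
chosen so that the congruence holds modulo $t^n$, where $n\leq N$. The
coefficient of $t^n$ in the difference of the two sides is
\[
s=\frac{\tr(A^n)}{n}
-\sum_{j:\,n_j\mid n}\frac{n_j}{n}\,a_j^{n/n_j}\tr\bigl(g_j^{n/n_j}\bigr).
\]
Lemma~\ref{lemma:formal}, applied to
$(I-tA)\oplus1\oplus\bigoplus_j(1-m_j)^{-1}$, shows that $s\in S\Cl$. If
$S=\integers$ then inductively $s_c=o(n,c)\geq0$, and we adjoin $s_c$ copies of
$g_ct^n$ for each $c$.

If $S$ is dense, we keep every $a_j$ below a number $\delta\leq\kappa^N$ fixed
in advance. The class of $g_j$ has positive coefficient in $\tr(A^{n_j})$, so
by the trace condition the sum subtracted in $s$ involves only classes $c$ with
$\tr_c(A^n)>0$. That sum has norm at most
$\sum a_j^2\leq\delta\sum_{d\leq N}|\tr(A^d)|$. Hence $s\geq0$, provided that
$\delta$ is small enough in terms of $A$ and $N$. Write each $s_c$ as a finite
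sum of elements $a\in S\cap(0,\delta)$, and adjoin the monomials $ag_ct^n$.
\done
\end{proof}

We also need a way of producing finite graphs from infinite series.

\begin{propn}\label{propn:truncate}
Let $Q$ be a square matrix over $R[t]$. Suppose that
\[
Q=(I-F)(I-C),
\]
where $C$ is a matrix over $tR_+[t]$ with no zero column, and $F$ is a matrix
over $tR_+[[t]]$ each of whose entries has full coefficients in all large
degrees. Then $Q\sim I-tB$ for some primitive matrix $B$.
\end{propn}
\begin{proof}
Take a large $M$, exceeding the degrees of $Q$ and $C$, and let $F_{\leq M}$ be
the part of $F$ of degree at most $M$. Put
\[
H=(F-F_{\leq M})(I-C)=(I-F_{\leq M})(I-C)-Q.
\]
By the first expression, $H$ has terms only in degrees above $M$. By the
second, it is therefore the part of $F_{\leq M}C$ in those degrees. So $H$ is a
non-negative polynomial matrix with no zero entry, and
\[
K=\begin{pmatrix}C&tI\\t^{-1}H&F_{\leq M}\end{pmatrix}
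\]
is a matrix over $tR_+[t]$. We have
\[
(I-K)\begin{pmatrix}I&0\\-t^{-1}C&I\end{pmatrix}
=\begin{pmatrix}I&-tI\\
-t^{-1}\bigl(H+(I-F_{\leq M})C\bigr)&I-F_{\leq M}\end{pmatrix},
\]
and eliminating the top left block leaves $(I-F_{\leq M})(I-C)-H=Q$. Thus
$Q\sim I-K$.

For each non-zero term $at^n$ of each entry $K_{ij}$, draw a path of $n$ edges
from $i$ to $j$, through $n-1$ new vertices, with weights $a,1,\ldots,1$. Let
$B$ be the adjacency matrix of the resulting graph. The block of $I-tB$ indexed
by the new vertices is unitriangular, hence a product of elementary matrices,
and eliminating it leaves $I-K$. So $Q\sim I-tB$.

The blocks $tI$ and $t^{-1}H$ make the graph strongly connected. A diagonal
entry of $F_{\leq M}$ provides closed walks of lengths $M-1$ and $M$ at one
vertex, both of full weight. A product of non-zero elements of $R_+$ is full as
soon as one factor is. So any two vertices are joined by walks of full weight
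and of every large length, and $B$ is primitive.
\done
\end{proof}

\section{Approximation by elementary matrices}
\label{sec:approx}

In this section signs play no part. Fix $\rho>0$ with $\kappa\rho<1$, and fix
$k\geq2$. For a series or a matrix of series $X=\sum X_nt^n$, put
\[
\|X\|=\|X\|_\rho=\sum_n|X_n|\rho^n.
\]
This norm is submultiplicative. Let $\Wi$ be the ring of series over $R$ of
finite norm. We say that a sequence of matrices over $\Wi$ \demph{converges} if
it does so both in norm and $t$-adically. Multiplication respects convergence,
and each element of $\Wi$ is the limit of its truncations. So every element of
$\El_k(\Wi)$ is a limit of elements of $\El_k(R[t])$.

We begin by strengthening Lemma~\ref{lemma:formal} so as to control the norm.
The idea is to follow a path of real matrices, rounding after each small step.

\begin{lemma}\label{lemma:approx}
Let $W$ be a $k\times k$ matrix over $\Wi$ with $W(0)=I$ and $\ell(W)=0$. Then
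$W$ is a limit of elements of $\El_k(R[t])$.
\end{lemma}
\begin{proof}
Take a small $\delta>0$, then any $N\geq1$ with
$\sum_{n\geq N}(\kappa\rho)^n\leq\delta^2$. Implied constants will depend only
on $k$ and $G$. Let $\Gamma$ be the set of matrices $X$ over $\reals G[[t]]$,
of finite norm, with $X\equiv I\bmod t^N$ and $\ell(X)=0$. It is closed under
multiplication.

We claim that if $X\in\Gamma$ and $\|X-I\|\leq3\delta$ then
$\|UX-I\|\leq\delta$ for some $U\in\El_k(\Wi)\cap\Gamma$.
Indeed, \eqref{eq:log} gives $\|\tr(X-I)\|=O(\delta^2)$, so
by~\eqref{eq:basis},
\[
X=I+\sum_by_b\,b+O(\delta^2)
\]
for some $y_b\in t^N\reals[[t]]$ of norm at most $3\delta$. Round the $n$th
coefficient of $y_b$ down to a multiple of $\kappa^n$, for every $n$. This
gives $y_b'\in t^NS[[t]]$ with $\|y_b-y_b'\|\leq\delta^2$. Each $1-y_b'g$ is a
unit of $\Wi$, by the geometric series, so $U=\prod_bU_b(-y_b')$ lies in
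$\El_k(\Wi)\cap\Gamma$. Finally $UX=I+O(\delta^2)$, which proves the claim when
$\delta$ is small.

By Lemma~\ref{lemma:formal}, multiplying $W$ on the left by an element of
$\El_k(R[t])$ gives a matrix $W_1\in\Gamma$. Since $\det W_1^{\reg}=1$, the
adjugate formula shows that $W_1^{-1}$ has finite norm. For $0\leq s\leq1$ put
$W_s(t)=W_1(st)$. This is a norm-continuous path in $\Gamma$ starting at $I$,
and $\|W_s^{-1}\|\leq\|W_1^{-1}\|$. So there are $0=s_0<\cdots<s_m=1$ with
\[
\|W_{s_{i-1}}^{-1}W_{s_i}-I\|\leq\delta
\qquad(1\leq i\leq m).
\]
If $U\in\El_k(\Wi)\cap\Gamma$ and $UW_{s_{i-1}}$ is within $\delta$ of $I$,
then $UW_{s_i}$ is within $3\delta$ of $I$ and the claim applies to it. By
induction on $i$ we obtain $U\in\El_k(\Wi)$ with $UW\equiv I\bmod t^N$ and
$\|UW-I\|\leq\delta$.

The element $U^{-1}=W(UW)^{-1}$ of $\El_k(\Wi)$ is then congruent to $W$ modulo
$t^N$ and within $\|W\|\delta/(1-\delta)$ of it. Let $\delta\to0$ and
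$N\to\infty$.
\done
\end{proof}

\begin{propn}\label{propn:approx}
Let $A$ be a $k\times k$ matrix satisfying the Perron condition, and suppose
that $\max\{\kappa,\mu\}<1/\rho<\lambda$. Let $T$ be a $k\times k$ matrix over
$\Wi$ with $T(0)=I$ and $\ell(T)=\ell(I-tA)$. Then $T$ is a limit of polynomial
matrices $Q$ with $Q\sim I-tA$.
\end{propn}
\begin{proof}
We would like to apply the lemma to $T(I-tA)^{-1}$, but must first remove its
pole at $\tau=1/\lambda$.

Every real number is $y(\tau)$ for some $y\in tS[[t]]$ of finite norm. To see
this, choose $y_n\in\kappa^n\integers$ successively so that the remainder after
the $n$th step lies in $[0,(\kappa\tau)^n)$; then $y_n=O(\kappa^n)$.

Now $\det\bar T=\det(I-t\bar A)$ vanishes at $\tau$, and $\El_k(\reals)$ acts
transitively on non-zero vectors. So by the previous paragraph there is
$V\in\El_k(\Wi)$, with entries in $S[[t]]$ and $V(0)=I$, such that
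$\bar T(\tau)V(\tau)v=0$. Here $v$ and $w$ are as in
Definition~\ref{defn:perron}. Put
\[
W=TV(I-tA)^{-1}
=\frac{e\,\bar TVvw}{1-\lambda t}
+TV\sum_{n\geq0}(A^n-\lambda^ne\,vw)t^n.
\]
The second summand has finite norm since $\mu\rho<1$. So does the first: if a
series $x$ of finite norm vanishes at $\tau$, then $x/(1-\lambda t)$ has $n$th
coefficient $-\sum_{j>n}x_j\lambda^{n-j}$, and hence norm at most
$\|x\|/(\lambda\rho-1)$.

Thus $W$ is a matrix over $\Wi$ with $W(0)=I$ and $\ell(W)=0$. In the equation
$T=W(I-tA)V^{-1}$, both outer factors are therefore limits of elements of
$\El_k(R[t])$.
\done
\end{proof}

\section{High series}
\label{sec:high}

In~\cite{FL}, an element of a commutative semigroup is called high if every
element is a summand of it. We adapt this by allowing the summand to be shifted
to a higher degree. For $\rho>0$ with $\kappa\rho<1$, let $\Gr_\rho$ be the
additive semigroup of series over $R_+$ whose $n$th coefficient is
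$O(\rho^{-n})$.

\begin{defn}\label{defn:high}
A series $f\in\Gr_\rho$ is \demph{high at $\rho$} if any, and hence all, of the
following is true:
\begin{enumerate}
\item for each $x\in\Gr_\rho$ and all large $M$, there is $f'\in\Gr_\rho$ with
$f=(\kappa t)^Mx+f'$
\item for some $\eps>0$, we have $f_n\geq\eps\rho^{-n}e$ for all large $n$
\item there are $M$ and $\eps>0$ such that $f+x\geq0$ whenever
$x\in t^MR[[t]]$ and $|x_n|\leq\eps\rho^{-n}$ for all $n$.
\end{enumerate}
\end{defn}

(To get (b) from (a), take $x_n=\kappa^n\lceil(\kappa\rho)^{-n}\rceil|G|e$.
Clearly (b) implies (c), and (c) implies (a) because $(\kappa\rho)^M\to0$.)

After halving $\eps$ in (c) we have $f+x\geq f/2$, so $f+x$ is again high. For
the same reason, the series $f'$ in (a) is high when $M$ is large.

\begin{lemma}\label{lemma:fixed}
Let $r\in tR_+[[t]]$, and let $y$ be the solution of $y=1+ry$.
\begin{enumerate}
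\item If $\bar r(\rho)\leq1$ then $y\in\Gr_\rho$.
\item If $\bar r(\rho)=1$ and $r$ is a polynomial with two consecutive full
coefficients, then $y$ is high at $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the recurrence $\bar y_n=\sum_j\bar r_j\bar y_{n-j}$ gives
$\bar y_n\leq\rho^{-n}$ by induction. For (b), the triangle inequality shows
that $\rho$ is the only zero of $1-\bar r$ in the disc $|t|\leq\rho$, and it is
simple. So by partial fractions, $\bar y_n\rho^n$ has a positive limit. If
$r_j\geq\eps e$ then $y_n\geq r_jy_{n-j}\geq\eps\bar y_{n-j}e$, which finishes
the proof.
\done
\end{proof}

The next result carries the main estimates. It distributes the closed walks of
$A$ among finitely many one-vertex graphs, one of which has a high series of
loops.

\begin{propn}\label{propn:factor}
Let $A$ satisfy the Perron and trace conditions, with $\lambda>\kappa$. Then
there are a number $\sigma$ with $\max\{\kappa,\mu\}<1/\sigma<\lambda$ and
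series $h,f_2,\ldots,f_k\in tR_+[[t]]$ such that $h$ is high at $\sigma$, each
$\bar f_i(\sigma)\leq1$, and
\[
\ell(I-tA)=\ell(1-h)+\sum_{i=2}^k\ell(1-f_i).
\]
\end{propn}
\begin{proof}
Let $N$ be large, and put
\[
\theta=1+\frac1{10N},\qquad
\sigma=\frac\theta\lambda,\qquad
z=\frac t\sigma,\qquad
L(z)=\sum_{n=1}^N\frac{z^n}n.
\]
Norms are taken at $\sigma$, so the norm of a series is the sum of the norms of
its coefficients as a series in $z$. For large $N$, the numbers $\mu\sigma$,
$\kappa\sigma$ and $\sqrt{\kappa\lambda}\,\sigma$ are all below some $\gamma<1$
independent of $N$. Call a series depending on $N$ \demph{negligible} if it is
divisible by $t^{N+1}$ and its norm is $o(1/N)$ as $N\to\infty$. Implied
constants are independent of $N$.

\emph{Step 1: the short cycles.}
Take monomials $m_j$ as in Lemma~\ref{lemma:cycles}. Each has
$\bar m_j(\sigma)<1$. In a degree $n>N$, only those whose degree is a proper
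divisor of $n$ contribute to $\sum_j\ell(1-m_j)$, and the coefficient of $t^n$
has norm at most
\[
\sum_{d\leq n/2}\kappa^{n-d}\,|\tr(A^d)|=O\bigl((\kappa\lambda)^{n/2}\bigr).
\]
Since also $\tr(A^n)=\lambda^n\tr e+O(\mu^n)$, we get
\begin{equation}\label{eq:step1}
\ell(I-tA)-\sum_j\ell(1-m_j)
=(\tr e)\sum_{n>N}\frac{\theta^nz^n}n+\text{negligible}.
\end{equation}

\emph{Step 2: a graph of slightly slower growth.}
Write $\exp L(z)=\sum d_nz^n$. (Classically, $d_n$ is the proportion of
permutations of $n$ letters with no cycle longer than $N$.) Then $d_n\geq0$,
and $d_n=1$ for $n\leq N$. Differentiating gives
$nd_n=d_{n-1}+\cdots+d_{n-N}$ for $n\geq N$, whence
$n(d_{n-1}-d_n)=d_{n-1-N}$ for $n>N$. So $(d_n)$ is non-increasing.

Define $q=\sum_{n\geq1}q_nt^n$ by letting $q_n$ be the largest multiple of
$|G|\kappa^n$ for which $\sum_{j\leq n}q_j\sigma^j\leq1-d_n$. By monotonicity,
$q_n\geq0$. Thus $qe\in tR_+[[t]]$ and $q(\sigma)\leq1$. Moreover,
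\[
\frac{1-q}{1-z}=\exp L(z)+\sum_{n>N}\delta_nz^n,
\qquad 0\leq\delta_n<|G|\gamma^n.
\]
As $\|\exp(-L)\|\leq\exp L(1)\leq3N$, the right-hand side is
$(1+\text{negligible})\exp L(z)$. Taking logarithms,
\begin{equation}\label{eq:step2}
\ell(1-qe)=-(\tr e)\log(1-q)
=(\tr e)\sum_{n>N}\frac{z^n}n+\text{negligible}.
\end{equation}
The series $f_i$ will be $qe$ and the $m_j$.

\emph{Step 3: a real model for what remains.}
Define real series $\phi=\sum\phi_nz^n$ and $p=\sum p_nz^n$ by
\[
\phi=\exp\bigl(L(\theta z)-L(z)\bigr),
\qquad
1-p=\frac{1-\theta z}{1-z}\,\phi.
\]
Then $-\log(1-p)=\sum_{n>N}(\theta^n-1)z^n/n$, so $p_n=0$ for $n\leq N$.
By~\eqref{eq:step1} and~\eqref{eq:step2}, the matrix
$X=(I-tA)\oplus\bigoplus_i(1-f_i)^{-1}$ over $R[[t]]$ satisfies
\begin{equation}\label{eq:step3}
\ell(X)=\ell(1-pe)+\eta,\qquad\eta\text{ negligible}.
\end{equation}

We have $\theta^N-1\leq1/9$, and $(\theta^n-1)/n$ increases with $n$. Hence the
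$\phi_n$ are non-negative with sum at most $\exp(1/9)\leq9/8$, and $\phi_0=1$.
For $n>N$, differentiation gives
\[
n\phi_n=\sum_{j=1}^N(\theta^j-1)\phi_{n-j}\leq\frac19\cdot\frac18,
\]
because $\phi_0$ does not occur in the sum. Since
$p_n=(\theta-1)\sum_{j<n}\phi_j-\phi_n$, it follows that
\begin{equation}\label{eq:model}
\frac1{12N}\leq\frac1{10N}-\frac1{72N}\leq p_n\leq1
\qquad(n>N).
\end{equation}

\emph{Step 4: rounding the model.}
For $a\in\reals G$, let $a^\natural$ be the average of the conjugates
$gag^{-1}$, so that $|a^\natural|=|\tr a|$. We construct
$h=\sum_{n\geq1}h_nt^n$ over $R$ with $\ell(1-h)=\ell(X)$, one coefficient at a
time. Suppose that $h_{<n}=\sum_{j<n}h_jt^j$ satisfies this equation modulo
$t^n$. By Lemma~\ref{lemma:formal}, the coefficient $s$ of $t^n$ in
$\ell(X)-\ell(1-h_{<n})$ lies in $S\Cl$, and we need only arrange that
$\tr h_n=s$. In each class $c$, give every element other than $g_c$ the
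coefficient $s_c/|c|$ rounded down to a multiple of $\kappa^n$, and give $g_c$
what is left of $s_c$. Then $h_n=0$ for $n\leq N$, and
$|h_n-h_n^\natural|\leq2|G|\kappa^n$ for all $n$. So $h-h^\natural$ is
negligible.

Define $a\in t\,\reals G[[t]]$ by $1-h=(1-pe)(1-a)$, that is,
\begin{equation}\label{eq:step4}
h=pe+a-p\bar ae.
\end{equation}
Since $e$ is central, $a-a^\natural=h-h^\natural$. By~\eqref{eq:step3} we have
$\ell(1-a)=\eta$, so
\[
\tr a=\eta-\sum_{m\geq2}\frac{\tr(a^m)}m.
\]
Put $\beta=\|\eta\|+\|h-h^\natural\|=o(1/N)$, and let $\alpha_n$ be the norm of
the part of $a$ of degree at most $n$. The last two equations give
\[
\alpha_n\leq\beta+\sum_{m\geq2}\frac{\alpha_{n-1}^m}m.
\]
Once $\beta\leq1/4$, induction from $\alpha_0=0$ yields $\alpha_n\leq2\beta$
for all $n$. So $\|a\|\leq2\beta$, and by~\eqref{eq:model}
and~\eqref{eq:step4}, the coefficient of each $z^n$ in $h-pe$ has norm at most
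$4\beta$.

Now fix $N$ so large that $4\beta\leq1/(24N|G|)$. For $n>N$, the coefficients
of $z^n$ in $h$ are then bounded and at least $e/(24N)$; for $n\leq N$ they are
zero. So $h$ is non-negative and high at $\sigma$.
\done
\end{proof}

It remains to join the one-vertex graphs together. This creates new closed
walks, but since $h$ is high we can compensate by subtracting them from $h$.

\begin{propn}\label{propn:target}
Let $A$ satisfy the Perron and trace conditions, with $\lambda>\kappa$. Then
for every large $k$ there are a number $\rho$ with
$\max\{\kappa,\mu\}<1/\rho<\lambda$ and $k\times k$ matrices $C$ over $tR_+[t]$
and $F$ over $tR_+[[t]]$, such that
\begin{enumerate}
\item $C$ has no zero column, and the entries of $(I-C)^{-1}$ lie in $\Gr_\rho$
\item every entry of $F$ is high at $\rho$
\item $T=(I-F)(I-C)$ satisfies $\|T\|_\rho<\infty$ and $\ell(T)=\ell(I-tA)$.
\end{enumerate}
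\end{propn}
\begin{proof}
Take $\sigma,h,f_2,\ldots,f_k$ from Proposition~\ref{propn:factor}, increasing
$k$ as required by adjoining zero series. By Lemma~\ref{lemma:fixed}(a), the
series $x=\sum_i(1-f_i)^{-1}$ lies in $\Gr_\sigma$. So if $u=(\kappa t)^M$ with
$M$ large, then $h=u^2x+h'$ for some $h'$ that is high at $\sigma$. Put
\[
T=\begin{pmatrix}
1-h'&-u&\cdots&-u\\
-u&1-f_2&&0\\
\vdots&&\ddots&\\
-u&0&&1-f_k
\end{pmatrix}.
\]
Eliminating the lower right block leaves $1-h$, so $\ell(T)=\ell(I-tA)$.

Write $\tau=1/\lambda$, so that $\tau<\sigma$. The polynomial
$\det(I-t\bar A)=(1-\bar h)\prod_i(1-\bar f_i)$ vanishes at $\tau$ and each
$\bar f_i(\tau)<1$. Hence $\bar h(\tau)=1$. On the other hand, $\bar h'$
diverges at $\sigma$. Let $r$ be a truncation of $h'$ long enough to have two
consecutive full coefficients and to satisfy $\bar r(\sigma)>1$. Since
$\bar r(\tau)<\bar h(\tau)=1$, there is $\rho\in(\tau,\sigma)$ with
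$\bar r(\rho)=1$. Then $\|T\|_\rho<\infty$, and $y=(1-r)^{-1}$ is high at
$\rho$ by Lemma~\ref{lemma:fixed}(b).

Let $C$ have first row $(r,u,\ldots,u)$ and all other rows zero. Then
$(I-C)^{-1}$ has first row $(y,yu,\ldots,yu)$ and agrees with $I$ elsewhere,
which proves (a). The matrix $D=I-C-T$ is non-negative and of finite norm at
$\rho$, and its first column $(h'-r,u,\ldots,u)$ has no zero entry. Put
$F=D(I-C)^{-1}$. Then $T=(I-F)(I-C)$, which proves (c). Each entry $F_{ij}$
lies in $\Gr_\rho$ and is at least $D_{i1}y$ or $D_{i1}yu$, which proves (b).
\done
\end{proof}

\section{The Main Theorem}
\label{sec:main}

Section~\ref{sec:approx} lets us approach the matrix $T$ just constructed, and
highness ensures that coming close is enough.

\begin{thm}\label{thm:main}
Let $S$ be a subring of $\reals$ containing $1$, let $G$ be a finite group, and
let $A$ be a square matrix over $SG$. Then $A$ is strong shift equivalent over
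$SG$ to a primitive matrix if and only if it satisfies the Perron condition and
the trace condition.
\end{thm}
\begin{proof}
Necessity is Proposition~\ref{propn:necessary}. Assume that both conditions
hold.

Suppose first that $S=\integers$ and $\lambda\leq1$. The non-zero eigenvalues
of $A^{\reg}$ have product a non-zero integer, so $\lambda=1$ and there are no
others. The trace of $A^{\reg}$ is divisible by $|G|$, so $G$ is trivial. Then
$A$ is similar over $\integers$ to a triangular matrix with diagonal
$(1,0,\ldots,0)$, and elimination shows that it is strong shift equivalent to
the primitive matrix $(1)$.

In every other case we can choose $\kappa<\lambda$. Take $\rho$, $C$, $F$ and
$T$ from Proposition~\ref{propn:target}, with $k\geq2$ at least the size of
$A$, and pad $A$ with zeros to size $k$. By Proposition~\ref{propn:approx}, $T$
is a limit of polynomial matrices $Q\sim I-tA$. For any such $Q$,
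\[
Q=(I-F')(I-C),
\qquad\text{where}\qquad
F'=F+(T-Q)(I-C)^{-1}.
\]
The difference $F'-F$ vanishes to the same order as $T-Q$, and its $n$th
coefficient has norm at most a fixed multiple of $\|T-Q\|_\rho\,\rho^{-n}$. So
by Definition~\ref{defn:high}(c) and the remark following it, we can choose $Q$
so that all entries of $F'$ are non-negative and high, with $F'(0)=0$.
Proposition~\ref{propn:truncate} then gives a primitive $B$ with
$I-tA\sim Q\sim I-tB$.
\done
\end{proof}

\begin{cor}
The Generalized Spectral Conjecture holds, in its strong form and hence in its
weak form, over every subring of $\reals$ containing $1$. So does the Spectral
Conjecture.
\end{cor}
\begin{proof}
Take $G$ to be trivial. For the last claim, apply the theorem to a companion
matrix.
\done
\end{proof}

\begin{cor}\label{cor:traces}
Let $B$ be a primitive matrix over $SG$. Every square matrix $A$ over $SG$ with
$\tr(A^n)=\tr(B^n)$ for all $n\geq1$ is strong shift equivalent over $SG$ to a
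primitive matrix.
\end{cor}
\begin{proof}
Combine the theorem with Proposition~\ref{propn:necessary}.
\done
\end{proof}

\begin{examples}
\begin{enumerate}

\item The matrix $A$ of the introduction has
\[
\det(I-tA)=(1-2t)\,\frac{1-t^4}{1-t^2}.
\]
So its numbers $o(n,c)$ are those of a vertex with two loops, increased by one
for $n=4$ and decreased from one to zero for $n=2$. Both conditions hold, and
the graph that we asked for exists.

\item Moves $UV\mapsto VU$ over $\reals$ preserve the Jordan blocks at non-zero
eigenvalues. So if a list of complex numbers is the non-zero spectrum of a
primitive real matrix, then every Jordan form of a real matrix with that
spectrum is the non-nilpotent part of the Jordan form of a primitive matrix.

\item The relation $\sim$ preserves cokernels. So for every integer matrix $A$
satisfying the two conditions, the cokernel of $I-tA$ over $\integers[t]$ is
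the dimension module of a mixing shift of finite type.

\item If $G$ is abelian then $\ell=-\log\det$. So a polynomial in
$1+t\,\integers G[t]$ is $\det(I-tB)$ for some primitive $B$ exactly when its
companion matrix satisfies the two conditions. In that case every strong shift
equivalence class with this determinant contains a primitive matrix.

\item Let $G$ be arbitrary, let $B$ be primitive, and let $Z$ be nilpotent.
Every character of $G$ vanishes on $\tr(Z^n)$, so $\tr(Z^n)=0$. By
Corollary~\ref{cor:traces}, $B\oplus Z$ is strong shift equivalent to a
primitive matrix. This example and the previous one answer realization
questions of~\cite{BS17}.

\end{enumerate}
\end{examples}

We close with three limits on how far the statement could be simplified. First,
the two forms of the trace condition are really different. An integer matrix
with eigenvalues $2,1,i,i,-i,-i$ has all its traces positive, so the theorem
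applies to it over every dense $S$; but $\tr(A^2)=1<3=\tr A$, so the condition
fails over $\integers$. Second, the trace condition must be imposed class by
class. For $G=\{1,g\}$, the matrix $A=\diag(3+g,-g,-g)$ satisfies the Perron
condition, and all powers of $\bar A$ and $A^{\reg}$ have positive trace, yet
$\tr A=3-g$. Third, as is well known, the size of the primitive matrix cannot
be bounded in terms of the size of $A$. A non-negative real $n\times n$ matrix
$B$ satisfies $(\tr B)^2\leq n\tr(B^2)$, so realizing the eigenvalues
$\sqrt{2+\eps},\,i,\,-i$ takes more than $2/\eps$ vertices.

\end{document}
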